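\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e_1}
\newcommand{\bn}{\mathbf n}
\newcommand{\bU}{\mathbf U}
\newcommand{\bo}{\mathbf o}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

\begin{document}
\title{The velocity at infinity of symmetric plane\\ steady flows is the prescribed one or zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Navier--Stokes system in a plane exterior domain with one axis of symmetry, using Leray's method with wide channels as the invading domains. For the flow past an obstacle we prove that, at every Reynolds number, the limiting solution tends at infinity either to the prescribed velocity or to zero. This reduces Leray's problem for symmetric obstacles to a Liouville conjecture. If the prescribed velocity is zero, it is always attained. Hence a solution vanishing at infinity exists for arbitrarily large symmetric boundary data with zero fluxes.
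\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be an exterior domain bounded by finitely many disjoint smooth closed curves $\Gamma_i$, which lie in a disc $B_{R_0}$ centered at the origin. We normalize the viscosity to one and consider the problem
\begin{equation}\label{NS}
\left\{\begin{aligned}
-\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p&=\mathbf0&&\text{in }\Omega,\\
\dv\bu&=0&&\text{in }\Omega,\\
\bu&=\ba&&\text{on }\partial\Omega,\\
\bu(z)&\to\lambda\be&&\text{as }|z|\to\infty.
\end{aligned}\right.
\end{equation}
Here $z=(x,y)$, and $\ba$ is smooth with zero flux through every $\Gamma_i$. The case $\ba=\mathbf0$, $\lambda>0$ is the flow past an obstacle, with $\lambda$ as the Reynolds number.

Leray \cite{Ler} solved the system in large discs, prescribing $\lambda\be$ on the outer circle, and let the radius grow. The limit is a \emph{$D$-solution} of (\ref{NS})$_{1,2,3}$, that is, $\nabla\bu\in L^2(\Omega)$. By the work of Gilbarg and Weinberger \cite{GW1,GW2}, Amick \cite{Amick}, and Korobkov, Pileckas and Russo \cite{KPR19}, every $D$-solution has a uniform limit $\bu_\infty$ at infinity. The question is whether $\bu_\infty=\lambda\be$.

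For the obstacle problem, Amick showed that Leray's solution is not identically zero in the symmetric case. Korobkov, Pileckas and Russo \cite{KPR21} removed the symmetry. They left two questions: is $\bu_\infty\ne\mathbf0$, and is $\bu_\infty=\lambda\be$? Korobkov and Ren \cite{KR22} answered both for small $\lambda$; see also \cite{GKR}. For large $\lambda$ both are listed as open in \cite{KR23,KR24,KZ}, notwithstanding the earlier announcement \cite{Soc}.

We work in Amick's symmetric class: $\Omega$ is invariant under $y\mapsto-y$, and the first components of $\ba$ and $\bu$ are even in $y$, while the second ones are odd. As invading domains we take the channels $\Omega_k=\Omega\cap\{|y|<H_k\}$, $H_k\to\infty$, with free-slip walls:
\begin{equation}\label{NSk}
\left\{\begin{aligned}
&\bu_k\text{ is symmetric and satisfies (\ref{NS})}_{1,2,3}\text{ in }\Omega_k,\\
&u_{k2}=\partial_yu_{k1}=0\ \text{ for }|y|=H_k,\qquad \bu_k-\lambda\be\in W^{1,2}(\Omega_k).
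\end{aligned}\right.
\end{equation}
Such solutions exist and have uniformly bounded Dirichlet integrals (Lemma~\ref{chan}). We call the weak limit of any subsequence a \emph{channel limit}. It is a symmetric $D$-solution, so $\bu_\infty=\mu\be$ for some $\mu\in\R$. We denote its drag by $F$; see (\ref{FM}).

Our main result says that for channel limits the two questions of \cite{KPR21} are equivalent.

\begin{ttt}\label{T1}
Let $\Omega$ be symmetric, $\ba=\mathbf0$, and let $\lambda>0$ be arbitrary. Every channel limit $\bu$ has one of the following two properties.
\begin{itemize}
\item[(i)] $\bu_\infty=\lambda\be$, so that $\bu$ solves (\ref{NS}).
\item[(ii)] $\bu_\infty=\mathbf0$, the drag satisfies $F\ge c\lambda$ with an absolute constant $c>0$, and the vorticity takes both signs on the upper half of every circle $|z|=r\ge R_0$.
\end{itemize}
\end{ttt}

It is conjectured (see \cite{Amick,KR23}) that a $D$-solution vanishing on $\partial\Omega$ and at infinity is zero. This Liouville property would exclude (ii).

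\begin{cor}\label{C1}
If the Liouville property holds for symmetric solutions in $\Omega$, then the flow past the obstacle exists for every $\lambda>0$.
\end{cor}

The paper \cite{KPR21} also treats $\lambda=0$ with constant $\ba$. It proves nontriviality, and records that the existence of a solution vanishing at infinity is open even for small $\ba$. In the symmetric class we settle this problem with no further hypothesis.

\begin{ttt}\label{T2}
Let $\Omega$ and $\ba$ be symmetric and $\lambda=0$. Then every channel limit tends to zero at infinity. In particular, (\ref{NS}) with $\lambda=0$ has a $D$-solution for symmetric data of any size, including all $\ba=\alpha\be$, $\alpha\in\R$.
\end{ttt}

Both theorems rest on the following one.

\begin{ttt}\label{T3}
Let $\Omega$ and $\ba$ be symmetric, and let $\bu$ be a channel limit with $\mu\ne0$. If $\mu F\ge0$ or $\mu\lambda\ge0$, then $\mu=\lambda$.
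\end{ttt}

These results do not solve Leray's problem, because we cannot exclude alternative (ii). They also need the symmetry, and they concern channels rather than discs. Dirichlet data on an outer circle create vorticity whose sign we cannot control.

\medskip
{\bf Further remarks on earlier work.} Finn and Smith \cite{FS} solved the obstacle problem for small $\lambda$. Galdi \cite{Gal99} proved that the hypothesis of Corollary~\ref{C1} gives solutions for an unbounded set of $\lambda$. For $\lambda=0$ and large data, existence was known under symmetry in \emph{both} axes \cite{Galbook,PR}, which forces $F=0$. There are also perturbative results near special flows, such as \cite{HW}. Solutions with $\lambda=0$ and $F\ne0$ were studied formally and numerically in \cite{GuW0}.

Let us outline the proof of Theorem~\ref{T3}. If $\mu\ne\lambda$, then $\bu_k$ departs from $\mu\be$ at some large distance. We blow down at that distance, in the spirit of \cite{KR22,GKR}, and obtain an Euler flow. Its vorticity is locally constant, as in the Prandtl--Batchelor theorem \cite{Bat}; we get this from Amick's function $\gamma$. We also show that the vorticity has one sign in the upper half-plane. For $\mu F<0$ these facts leave no room for a nontrivial limit.

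For $\mu F>0$ the limit may be a vortex patch of Sadovskii type lying in the wake. Such patches exist \cite{CJS}; see also \cite{Sad26}. They are the eddies of Chernyshenko's formal theory \cite{Cher}, from which we take the idea of comparing their vorticity and energy balances. We prove that the patch is at least as flat as a circle. We then show that the wake would make it dissipate strictly more energy than conservation of momentum allows.

\section{Notations and preliminaries}

We write $S_r=\partial B_r$, $A_r=\{r<|z|<2r\}$, $\Sigma=\{|y|<x\}$ and $D(E)=\int_E|\nabla\bu|^2$. The mean of $\bu$ over $S_r$ is $\bar\bu(r)$. A superscript $+$ denotes the part of a set where $y>0$. We fix a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\eta'<0$ in between, and put $\eta_r(z)=\eta(|z|/r)$. Constants do not depend on $k$, and we pass to subsequences freely.

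\subsection*{Identities and known results}

Let $\psi$ be the stream function, odd in $y$, with $\nabla\psi=(-u_2,u_1)$. Put
\[
\omega=\Delta\psi,\qquad\Phi=p+\tfrac12|\bu|^2,\qquad\gamma=\Phi-\omega\psi,
\]
and let $\cL=\Delta-\bu\cdot\nabla$, $\cL^*=\Delta+\bu\cdot\nabla$. With $\nabla^\perp=(-\partial_y,\partial_x)$,
\begin{equation}\label{id}
\nabla\Phi=\omega\nabla\psi-\nabla^\perp\omega,\qquad\cL\omega=0,\qquad\cL\Phi=\omega^2,\qquad\cL^*\psi=\omega.
\end{equation}
A \emph{subsolution} is a function with $\cL v\ge0$ in the weak sense; $|\omega|$ and $\omega_\pm$ are examples. The function $\gamma$, introduced in \cite{Amick}, satisfies
$\dv\bigl[(\nabla\gamma+\psi\nabla^\perp\gamma)/(1+\psi^2)\bigr]=0$. It therefore obeys the two-sided maximum principle. We also have
\begin{equation}\label{mean}
\frac{d}{dr}\bar u_1(r)=\frac1{2\pi r^2}\int_{S_r}y\,\omega\,ds.
\end{equation}

The drag and the energy flux are
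\begin{equation}\label{FM}
F=\int_{S_r}(\omega n_2-pn_1-u_1\bu\cdot\bn)\,ds,\qquad
M(r)=\int_{S_r}(\omega\,\partial_n\psi-\Phi\,\bu\cdot\bn)\,ds.
\end{equation}
The drag does not depend on $r$, and $M'(r)=\int_{S_r}\omega^2\,ds$. Integration by parts along $S_r$ gives
\begin{equation}\label{FM2}
\begin{aligned}
M&=\int_{S_r}\bigl[\psi(\omega\,\bu\cdot\bn-\partial_n\omega)+\omega\,\partial_n\psi\bigr]ds,\\
F&=\int_{S_r}\bigl[y(\omega\,\bu\cdot\bn-\partial_n\omega)+\omega n_2\bigr]ds
+\int_{S_r}\bigl[\tfrac12|\bu|^2n_1-u_1\bu\cdot\bn\bigr]ds.
\end{aligned}
\end{equation}
The last integral is unchanged when a constant multiple of $\be$ is subtracted from $\bu$.

Put $J(r,g)=-\int\omega\,g(\psi)\,\bu\cdot\nabla\eta_r$, and write $J(r)$ when $g(\psi)=\psi$. By (\ref{FM2}), the mean of $M$ over $(r,2r)$ with weight $|\eta_r'|$ equals
\begin{equation}\label{avg}
-\int\omega\,(\psi\,\bu\cdot\nabla\eta_r+2\nabla\psi\cdot\nabla\eta_r+\psi\Delta\eta_r)
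=J(r)+O\Bigl(\frac1r\int_{A_r}|\omega|\Bigr),
\end{equation}
provided $\bu$ is bounded.

\begin{lem}[{\cite{GKR,KR24}}]\label{basic}
There is an absolute constant $C$ with the following properties.
\begin{itemize}
\item[(a)] A $D$-solution in $B_r$ satisfies $|\bu(0)-\bar\bu(r)|^2\le C\,D(B_r)$.
\item[(b)] A $D$-solution in $A=\{r_1<|z|<r_2\}$ satisfies
\[
|\bar\bu(r_2)-\bar\bu(r_1)|^2\le C\ln\Bigl(2+\frac1{r_1m}\Bigr)D(A),\qquad m=\max_{[r_1,r_2]}|\bar\bu|.
\]
\end{itemize}
\end{lem}

\begin{lem}\label{asym}
The velocity and the pressure of a $D$-solution in $\Omega$ have uniform limits at infinity \cite{GW2,KPR19}. If the solution is symmetric and $\bu_\infty=\be$, then uniformly as $|z|\to\infty$,
\[
\omega=F\omega_0+o(|z|^{-1}),\qquad\omega_0=\frac{y}{4\sqrt\pi\,|z|^{3/2}}\,e^{-(|z|-x)/2}.
\]
\end{lem}

The second statement is a weak form of the expansion of Babenko and Clark \cite{Bab,Clark}. That expansion applies to $D$-solutions by \cite{Saz}; see also \cite[Chapter XII]{Galbook} and \cite{GuW}.

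\subsection*{Solutions in channels}

\begin{lem}\label{chan}
Problem (\ref{NSk}) has a solution. All its solutions satisfy $D(\Omega_k)\le C$, and $|\bu_k|\le C$ outside $B_{2R_0}$. For $2R_0\le r\le H_k$,
\begin{gather}
\sup_{\Omega_k\setminus B_r}|\omega_k|\le Cr^{-3/4},\label{gw}\\
M_k(r)+\int_{\Omega_k\setminus B_r}\omega_k^2=\lambda F_k,\label{en}\\
|\bar\bu_k(H_k)-\lambda\be|^2\le C\,D(\Omega_k\setminus B_{H_k/2}),\label{poin}
\end{gather}
and the constant in (\ref{poin}) is absolute. If $2r\le H_k$, then for $v=(\omega_k)_+$ and for $v=(\omega_k)_-$,
\begin{equation}\label{kato}
\int_{\partial\Omega_k^+\setminus B_{2r}}|\partial_nv|\,ds\le\frac Cr\int_{A_r^+}v.
\end{equation}
\end{lem}

\begin{proof}
Write $\bu_k=\lambda\be+\mathbf b+\mathbf v$. Here $\mathbf b$ is a symmetric Leray--Hopf extension of $\ba-\lambda\be$, supported in $B_{R_0}$, with $|\int(\mathbf v\cdot\nabla)\mathbf v\cdot\mathbf b|\le\frac12\int|\nabla\mathbf v|^2$. The field $\mathbf v$ vanishes on $\partial\Omega$, is tangent to the walls, and has zero flux through cross-sections. So it satisfies Poincar\'e's inequality in the channel. The usual energy estimate and Galerkin's method give existence and $D(\Omega_k)\le C$. Poincar\'e's inequality also gives (\ref{poin}).

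Reflection in the walls extends $\bu_k$ to a smooth $y$-periodic solution. We use this extension in all local estimates. Lemma~\ref{basic} then gives $|\bu_k|\le C$.

By Caccioppoli's inequality, $\int_{A_{r/2}}|\nabla\omega_k|^2\le C/r$. Hence on some circle in $A_{r/2}$ we have $\max\omega_k^2\le2\int|\omega_k||\nabla\omega_k|\,ds\le Cr^{-3/2}$. Since $\omega_k$ vanishes on the walls and at infinity, the maximum principle gives (\ref{gw}).

As $x\to\pm\infty$, $\bu_k\to\lambda\be$ together with its derivatives. Also $p_k\to p_k^\pm$, because $\int(p_k+u_{k1}^2)\,dy$ is constant for $\pm x>R_0$. The divergence theorem gives $F_k=2H_k(p_k^--p_k^+)$ and (\ref{en}). To get (\ref{kato}), test $\cL v\ge0$ in $\Omega_k^+$ with $1-\eta_r$.
\end{proof}

We normalize the pressure so that $\Phi_k\to0$ as $x\to-\infty$. Then $\Phi_k\to-F_k/2H_k$ as $x\to+\infty$. By (\ref{id}), $\partial_x\Phi_k=\partial_y\omega_k$ on the axis and on the walls, and $\partial_y\Phi_k=0$ on the walls.

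\subsection*{Nearly uniform flows}

In the next three lemmas $\bu$ stands for one of the $\bu_k$. Put
\[
\varrho=\sqrt{x^2+\psi^2},\qquad s=\varrho-x,\qquad\text{so that}\quad\psi^2\le2s\varrho.
\]
If $|\bu-\be|\le\delta_0$ in an annulus centered at the origin, then $|\psi-y|\le2\delta_0|y|$ there.

\begin{lem}\label{barr}
There is an absolute $\delta_0>0$ with the following property. Let $|\bu-\be|\le\delta_0$ in such an annulus, $N\ge0$, and $\kappa\in\{\frac18,\frac14\}$. Then for $|z|\ge\rho(N)$,
\begin{align*}
\cL(\varrho^{-N}e^{-\kappa s})&\le\varrho^{-N-1}\Bigl(2N-\frac{1+s}{20}\Bigr)e^{-\kappa s},\\
\cL(\varrho^{-N}se^{-s})&\ge\tfrac12\varrho^{-N-1}(1+s^2)e^{-s}\qquad\text{if }N\ge8.
\end{align*}
\end{lem}

\begin{proof}
For $V=V(x,\psi)$ we have
\[
\cL V=V_{xx}+2\psi_xV_{x\psi}+|\bu|^2V_{\psi\psi}+\omega V_\psi-u_1V_x.
\]
In the variables $(x,\psi)$, $s_x=-s/\varrho$, $|\nabla s|^2=2s/\varrho$, and $|\nabla^2s|=\Delta s=1/\varrho$. Using (\ref{gw}) we obtain
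\begin{gather*}
\varrho^{N+1}\cL(\varrho^{-N}g(s))=2sg''+(1+s)g'+Ng+\mathcal E,\\
|\mathcal E|\le(C\delta_0+C_N\varrho^{-1/4})(1+s)(|g|+|g'|+|g''|)+C\delta_0N|g|,
\end{gather*}
with $C$ absolute. For $g=e^{-\kappa s}$ the main term is at most $(N-\frac3{32}(1+s))g$. For $g=se^{-s}$ it equals $(s^2-4s+1+Ns)e^{-s}$. Both inequalities follow.
\end{proof}

Part (b) of the next lemma is a version of Nash's argument \cite{Nash}.

\begin{lem}\label{nash}
Let $v$ be a subsolution in an upper half-annulus, with $0\le v\le|\omega|$.
\begin{itemize}
\item[(a)] Suppose that the radii are $\rho$ and $\rho'$, that $|\bu-\be|\le\delta_0$, and that $v\le Ce^{-c|z|}$ outside $\Sigma$ for $|z|\ge100\rho$. Then $\int_{A_r^+}yv\le C\rho r$ for $200\rho\le r\le\rho'/4$.
\item[(b)] Suppose that the radii are $r$ and $8r$, that $v\le m$, and that $\int yv\le Cr$. Then $\max_{S_t^+}v\le Cr^{-2/5}m^{3/5}$ for some $t\in(2r,4r)$.
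\end{itemize}
\end{lem}

\begin{proof}
(a) Test $\cL v\ge0$ with $\psi(\eta_r-\eta_\rho)$. Since $\int v|\omega|\le C$ and $\int_{A_t^+}v\le Ct$, we get $-\int v\psi\,\bu\cdot\nabla\eta_r\le C\rho$. In $\Sigma$ we have $\bu\cdot z\ge|z|/2$. Varying $r$ gives the claim.

(b) Splitting the domain at $y=m^{-1/2}$ gives $\int v^2\le Cm^{3/2}r$. By Caccioppoli's inequality there is $t\in(2r,4r)$ with
\[
I:=\int_{S_t^+}|\nabla v|^2ds\le Cm^{3/2}/r,\qquad\int_{S_t^+}yv\,ds\le C.
\]
Let $b=\max_{S_t^+}v$. Since $v=0$ on the axis, $v\ge b/2$ on an arc of length at least $b^2/4I$. Hence $b^5\le CI^2$.
\end{proof}

If $v$ obeys the maximum principle, part (b) says that $\alpha(r)=r\sup_{|z|\ge r}v$ satisfies
\begin{equation}\label{iter}
\alpha(4r)\le C\alpha(r)^{3/5}.
\end{equation}

\begin{lem}\label{gap}
Let $c\ne0$ be fixed, $R=R_k\to\infty$, and $R^{100}\le H_k$. Suppose that $|\bu_k-c\be|\le\delta_0|c|$ for $R\le|z|\le R^{100}$. Then for some $t\in(R^{10},2R^{10})$,
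\[
M_k(t)=\bar u_{k1}(t)F_k+o(1).
\]
\end{lem}

\begin{proof}
By scaling we may take $c=1$. Let $m\le CR^{-75}$ be the maximum of $|\omega|$ on the outer circle, and let $v=(|\omega|-m)_+$. Lemma~\ref{barr} with $N=0$ gives $v\le Ce^{(3R-s)/4}$. In particular, $v\le C|z|^{-10}$ where $y^2\ge CR|z|$.

Put $r=R^{10}$. By Lemma~\ref{nash}(a), (\ref{gw}) and local estimates, for $200R\le t\le r^3$ we have
\[
\int_{A_t}|y\omega|\le CRt,\qquad\int_{A_t}(1+y^2)(\omega^2+|\nabla\omega|^2)\le CR^{3/2}t^{3/4}.
\]

Let $G$ be the Green function of the upper half-plane. Write $\psi=-G\omega'-G\omega''+\psi_0$. Here $\omega'$ is the restriction of $\omega$ to $\{r/4<|z|<8r\}$, and $\omega''$ is its restriction to the rest of $\{200R<|z|<r^3\}$.

By Hardy's inequality, $\|\nabla G\omega'\|_2^2\le4\|y\omega'\|_2^2\le Cr^{9/10}$. Since $|\nabla_zG|\le Cy'/|z-z'|^2$, we have $|\nabla G\omega''|\le CR/r$ in $A_r$. The function $\psi_0$ is harmonic and odd in $\{200R<|z|<r^3\}$, and $|\nabla\psi_0|\le Cr^{3/4}$ by (\ref{gw}). The Laurent series of $\partial_z\psi_0$ has no term $1/z$. So $\nabla\psi_0=(0,c')+O(1/r)$ in $A_r$, for some constant $c'$. Altogether,
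\[
\int_{A_r}|\bu-c'\be|^2\le Cr^{9/10}.
\]

Now apply (\ref{FM2}), and use Hardy's inequality on $S_t$ for $\psi-c'y$. This gives
\[
|M(t)-c'F|\le C\int_{S_t}\bigl(|\bu-c'\be|^2+(1+y^2)(\omega^2+|\nabla\omega|^2)\bigr)ds.
\]
For a suitable $t\in(r,2r)$ the right-hand side is $O(r^{-1/10})$. For this $t$ we also have $\bar u_1(t)=c'+o(1)$.
\end{proof}

\subsection*{The limiting Euler flows}

Let $\Pi=\{0<y<h\}$ with $0<h\le\infty$, and let $G>0$ be its Green function.

\begin{lem}\label{euler}
Let $\varpi\ge0$, $\varpi\not\equiv0$, be bounded with bounded support. Let $\mu_+>0$, $\Psi=\mu_+y-G\varpi$ and $\bU=(\Psi_y,-\Psi_x)$. Suppose that
\begin{equation}\label{PB}
\nabla(\varpi\Psi)=\varpi\nabla\Psi,\qquad\varpi\Psi\le0.
\end{equation}
Then the following holds after a horizontal translation. The set $E=\{\Psi<0\}$ is bounded by a segment $[-d,d]$ of the axis and by the graph $\Gamma$ of an even $C^1$ function on $(-d,d)$, decreasing in $|x|$. In $\Pi\setminus\overline E$ we have $\Psi>0$. Further, $U_1>0$ on $\Gamma$ and for $|x|>d$, while $U_1<0$ on the open segment.

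Moreover, for $x_0<-d$ put
\[
t_0=\int_{x_0}^{-d}U_1(x,0)\,dx,\qquad T=\int_\Gamma|\bU|\,ds,\qquad\beta=\arctan\sqrt{T/t_0}.
\]
Then
\begin{equation}\label{demand}
\frac{\mu_+}{U_1(x_0,0)}<1+\frac{\tan\beta-\beta}{\pi}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Symmetry.} The set $E$ is bounded. By (\ref{PB}), $\varpi$ is a positive constant on each component of $E$ and vanishes a.e.\ elsewhere. For $z\in E$, let $c(z)$ be the abscissa of the midpoint of the maximal horizontal interval of $E$ through $z$. Since $\Psi=0$ at both ends of this interval, $\int\varpi c\,\Psi_x=0$. Antisymmetrizing, we get
\[
\iint\varpi(z)\varpi(z')\bigl(c(z)-c(z')\bigr)\,\partial_xG(z,z')\,dz\,dz'=0.
\]
The kernel $G$ is even and strictly decreasing in $|x-x'|$. So every pair of intervals with different midpoints contributes negatively. (This is the infinitesimal form of the continuous Steiner symmetrization used in \cite{GPSY}.) Hence $c$ is a.e.\ constant, say $c=0$.

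Thus $\varpi$ is even in $x$ and nonincreasing in $|x|$. Consequently $f=\Psi_x>0$ in $Q=\Pi\cap\{x>0\}$, and $U_1(x,0)$ is strictly increasing for $x>0$.

\emph{Monotonicity in the angle.} Put $g=x\Psi_y-y\Psi_x-x\Psi/y$. Both $f$ and $g$ belong to $W^{1,2}_{\rm loc}(\overline Q)$ and vanish on the coordinate axes. If $h<\infty$, then $f=0$ and $g\ge0$ for $y=h$. At infinity, $f|\nabla g|+|g||\nabla f|=O(|z|^{-4})$.

A direct computation, justified by mollification, gives
\[
\dv(f\nabla g-g\nabla f)=\frac{2fg}{y^2}-\frac xyf\varpi-x\dv(\varpi\bU)
+\frac xy\bigl(\partial_x(\varpi\Psi)-\varpi\Psi_x\bigr).
\]
The last two terms vanish by (\ref{PB}). So $q=g/f$ satisfies $\dv(f^2\nabla q)\le2y^{-2}f^2q$. Testing with $\chi\min(q_-,1)$, where $0\le\chi\in C_0^\infty(Q)$, we obtain
\[
\int\frac{2f^2}{y^2}\,q_-\min(q_-,1)\,\chi\le\int\bigl(f|\nabla g|+g_-|\nabla f|\bigr)|\nabla\chi|.
\]
By Hardy's inequality the right-hand side tends to zero along standard cutoffs $\chi\uparrow1$. Hence $g\ge0$.

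It follows that $\partial_y(\Psi/y)=g/(xy)+f/x>0$ in $Q$. So $\Psi/y$ increases in both variables. At the highest point of $\overline E$, Hopf's lemma gives $\Psi_y>0$. This proves the stated description of $E$ and of the sign of $U_1$. On $\Gamma\cap Q$ we have $z\cdot\bU=g\ge0$. Thus $|z|$ is nondecreasing along $\Gamma$ from its top to $(d,0)$.

\emph{The height of $E$.} Let $Z(\zeta)=\sigma\zeta+\dots$, $\sigma>0$, map $\{|\zeta|>1\}$ conformally onto the exterior of $\overline E$ and its mirror image. Write $\log(Z/\sigma\zeta)=P-i\widetilde P$ at $\zeta=e^{i\theta}$.

The function $P$ is even and $\pi$-periodic, has mean zero, and is nonincreasing on $[0,\pi/2]$. So on this interval it is a superposition, with a positive measure, of the functions $P_b=\mathbf 1_{\{\theta<b\}}-2b/\pi$. Their conjugates are
\[
\widetilde P_b=\frac1\pi\log\frac{\tan b+\tan\theta}{|\tan b-\tan\theta|}\ge0.
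\]
For $\theta>b$ we have $P_b<0$. For $\theta<b$ we have $\widetilde P_b\cot\theta\ge\frac2\pi\cot b\ge1-2b/\pi=P_b$. Hence $P\le\widetilde P\cot\theta$. By concavity of $\log\sin$,
\[
y=\sigma e^P\sin(\theta-\widetilde P)\le\sigma\sin\theta\qquad\text{on }\Gamma.
\]

Let $\Psi^0=\mu_+\sigma\operatorname{Im}(\zeta+1/\zeta)$. This is the potential flow past $E$ in the half-plane. The point $Z(e^{i\theta})$ divides $\Gamma$ into two arcs, and the integrals of $|\nabla\Psi^0|$ over them are $2\mu_+\sigma(1\pm\cos\theta)$. Since $\Psi^0\le\mu_+y$, the maximum principle gives $\Psi\ge\Psi^0$ in $\Pi\setminus\overline E$. So $|\bU|\ge|\nabla\Psi^0|$ on $\Gamma$. If $\tau=\int|\bU|\,ds$ is measured along $\Gamma$ from $(-d,0)$, it follows that
\[
\mu_+y\le\tfrac12\sqrt{\tau(T-\tau)}\qquad\text{on }\Gamma.
\]

\emph{Proof of (\ref{demand}).} The complex potential $\phi+i\Psi$, normalized by $\phi(x_0,0)=0$, maps $\Pi\setminus\overline E$ conformally onto a strip or a half-plane. It sends $\Gamma$ to $(t_0,t_0+T)$. The bounded harmonic function $\mu_+y-\Psi$ vanishes on the rest of the boundary. So it is at most the half-plane Poisson integral of its values on $(t_0,t_0+T)$. Comparing normal derivatives at $\phi=0$, we get
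\[
\frac{\mu_+}{U_1(x_0,0)}-1\le\frac1{2\pi}\int_0^T\frac{\sqrt{\tau(T-\tau)}}{(\tau+t_0)^2}\,d\tau
=\frac{(1-\cos\beta)^2}{4\cos\beta}.
\]
Finally, $\frac14(1-\cos\beta)^2<\frac1\pi(\sin\beta-\beta\cos\beta)$ for $0<\beta<\pi/2$. Indeed, both sides vanish at $0$, and the inequality between their derivatives is $1-\cos\beta<2\beta/\pi$.
\end{proof}

\section{Proof of the main theorems}

We first prove Theorem~\ref{T3}. Replacing $\bu_k(z)$ by $\mu^{-1}\bu_k(z/\mu)$, we may assume that $\mu=1$. Then $F\ge0$ or $\lambda\ge0$, and we have to show that $\lambda=1$. The convergence $\bu_k\to\bu$ is smooth on compact sets. There are eight steps.

\step1 \emph{Decay of the vorticity.}
Put $\delta=\delta_0/4$. Fix $\rho$ so large that $|\bu-\be|\le\delta/2$ outside $B_\rho$ and Lemma~\ref{barr} applies with $N=0,1$. Let $L=L_k\le H_k$ be the largest radius such that $|\bu_k-\be|\le\delta$ for $\rho\le|z|\le L$. Then $L\to\infty$, and
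\begin{equation}\label{stop}
\text{either }L=H_k,\quad\text{or }|\bu_k-\be|=\delta\text{ somewhere on }S_L.
\end{equation}
We claim that
\begin{equation}\label{neck}
|\omega_k|\le C|z|^{-1}e^{-s/4}+C/L\qquad\text{for }\rho\le|z|\le L.
\end{equation}

We work in the upper half of this annulus. Put $t=x+L/2$, $\zeta=\psi_k+\sqrt L$, and
\[
W=K\zeta^2/t+\Theta(x),\qquad\Theta(x)=K_1\int_{-\infty}^x(\rho^2+x'^2)^{-3/4}dx'.
\]
Where $t\ge1$ we have $t\le2\zeta^2$ and $2K\zeta|\omega_k|/t\le K^2\zeta^2/t^2+\omega_k^2$. Therefore
\begin{align*}
e^W\cL e^{-W}&=|\nabla W|^2-\Delta W+\bu_k\cdot\nabla W\\
&\ge(2K^2-CK)\zeta^2/t^2+u_{k1}\Theta'-\Theta''-\omega_k^2.
\end{align*}
By (\ref{gw}) this is nonnegative for large fixed $K$ and $K_1$. Define
\[
Z=\bigl(e^{-W}-e^{(x-L/2)/2}-e^{-L}\bigr)_+\quad\text{for }t\ge1,\qquad Z=0\quad\text{for }t<1.
\]
Then $Z$ is a subsolution, $0\le Z\le1$, and $Z=0$ on $S_L$. On $S_{\theta L}$ we have $\psi_k^2\le3\theta Ls$. So for a small fixed $\theta>0$ we get $W\le C+s/8$, and hence $Z\ge ce^{-s/4}$, on $S_{\theta L}$.

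Let $m=\max_{S_L}|\omega_k|$ and $v=\bigl(|\omega_k|-m(1-Z)\bigr)_+$. This subsolution vanishes on $S_L$ and on the axis. Lemma~\ref{barr} with $N=0$ gives $v\le Ce^{-s/4}$. Lemma~\ref{nash} and (\ref{iter}) then give $v\le C/|z|$. Using the supersolution $\varrho^{-1}e^{-s/4}$ in $\{s>40\}$, we conclude that $v\le C|z|^{-1}e^{-s/4}$. Thus
\[
|\omega_k|\le m+(C/L-cm)\,e^{-s/4}\qquad\text{on }S_{\theta L}.
\]
But $\max_{S_{\theta L}}|\omega_k|\ge m$ by the maximum principle. Hence $m\le C/L$, and (\ref{neck}) follows.

We record three consequences. First, by (\ref{mean}),
\begin{equation}\label{drift}
\Bigl|\frac d{dr}\bar u_{k1}\Bigr|\le C(r^{-2}+1/L)\qquad\text{for }\rho\le r\le L.
\end{equation}

Second, the limit satisfies $|\omega|\le C|z|^{-1}e^{-s/4}$. By local estimates, so do $\nabla\omega$ and $\nabla^2\omega$. Since $\partial_x\omega_0=O(|z|^{-2})$, Lemma~\ref{asym} and interpolation give
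\begin{equation}\label{prof}
|\omega-F\omega_0|+|\partial_x\omega|=o(|z|^{-1})\,e^{-s/8}.
\end{equation}
Now (\ref{avg}) and (\ref{en}) yield
\begin{equation}\label{Minf}
M(\infty)=F\le\lambda F.
\end{equation}

Third, by (\ref{kato}) we have $|\Phi_k|\le Cr^{-1}\int_{A_r}|\omega_k|$ on the walls and on the negative axis outside $B_{2r}$. Hence $\Phi_k\to\Phi$ locally, where $\Phi$ and $\gamma$ tend to zero at infinity. The maximum principles give
\begin{equation}\label{gam}
\lim_{r\to\infty}\limsup_{k\to\infty}\ \sup_{\Omega_k\setminus B_r}\bigl(|\gamma_k|+(\Phi_k)_+\bigr)=0.
\end{equation}

We can now dispose of the case $F=0$. By (\ref{en}) and (\ref{Minf}), $\lim_k\int_{\Omega_k\setminus B_r}\omega_k^2$ tends to zero as $r\to\infty$. Since $|\nabla\bu|^2=\omega^2-2\det\nabla\bu$, this integral differs from $D(\Omega_k\setminus B_r)$ by at most $Cr\int_{S_r}|\nabla\bu_k|^2ds$. The difference is small for suitable large $r$. Lemma~\ref{basic}(b) and (\ref{poin}) then give $\lambda=1$. From now on $F\ne0$.

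\step2 \emph{The sign of the vorticity.}
Call a quantity \emph{negligible} if it is $O(L^{-N})$ for every $N$, and denote such quantities by $\bo$. Call a length \emph{tempered} if it is at most a fixed power of $L$. We claim that in $\Omega_k^+\setminus B_{\sqrt L}$,
\begin{equation}\label{sign}
(\operatorname{sgn}F)\,\omega_k\ge-\bo,\qquad\text{and}\qquad\Phi_k\le\bo\quad\text{if }F>0.
\end{equation}

Fix $N\ge8$. By Lemma~\ref{barr}, the function
\[
V=\varrho^{-N}(Ase^{-s}-e^{-s/8})
\]
is a subsolution for $\rho(N)\le|z|\le L$, if $A=A(N)$ is large. It is negative on the axis. Moreover, $V\le-\frac12\varrho^{-N}e^{-s/8}$ unless $s$ lies in a fixed compact subset of $(0,\infty)$. Hence by (\ref{prof}) there are a large $\rho'$ and an $\epsilon>0$ such that $(\operatorname{sgn}F)\,\omega>\epsilon V$ on the closed upper half of $S_{\rho'}$.

Integrating $\partial_y\Phi=u_1\omega-\partial_x\omega$ and using (\ref{prof}), we get, for $y\ge0$,
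\[
-\Phi=F\int_y^\infty\omega_0\,dy'+o(|z|^{-1/2})\,e^{-s/8}.
\]
So if $F>0$ we can also arrange that $-\Phi>\epsilon V$ on $S_{\rho'}$. Both strict inequalities hold for $\bu_k$ when $k$ is large.

Let $w=(\operatorname{sgn}F)\,\omega_k$ in $\Omega_k^+\setminus B_{\rho'}$, or $w=-\Phi_k$ in $\Omega_k\setminus B_{\rho'}$. In both cases $\cL w\le0$. The function $v=\epsilon\eta_{L/2}V-w$ satisfies $\cL v\ge-CL^{-N}\mathbf1_{B_L}$. It is nonpositive on $S_{\rho'}$ and at infinity. On the rest of the boundary $v\le0$ in the first case, and $\partial_nv=0$ in the second.

Test with $(v-\tau)_+$, let $\tau\downarrow0$, and use Poincar\'e's inequality in $B_L\setminus B_{\rho'}$. This gives $\|v_+\|_{L^2(B_L)}\le CL^{4-N}$. By the local bound for subsolutions, $v\le CL^{4-N}$ on $S_{\sqrt L}$. So $w\ge-CL^{-N/2}$ on this circle, and also outside it by the minimum principle. Since $N$ is arbitrary, (\ref{sign}) follows.

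\step3 \emph{Blow-down.}
Let $\Lambda=\Lambda_k\in[L,H_k]$ be tempered, and suppose that $|\omega_k|\le C/|z|$ for $\rho\le|z|\le\Lambda$. Put
\[
\Psi_k(z)=\frac{\psi_k(\Lambda z)}{\Lambda},\qquad\bU_k(z)=\bu_k(\Lambda z),\qquad\varpi_k(z)=\Lambda\,\omega_k(\Lambda z).
\]
Let $h=\lim H_k/\Lambda\in[1,\infty]$. Away from the origin, $\varpi_k\to\varpi$ weakly-$*$ and $\Psi_k\to\Psi$ in $C^1_{\rm loc}$. The limit has bounded velocity $\bU$, and $\nabla\bU\in L^2(\Pi)$. If $h<\infty$, then $\Psi=\lambda h$ for $y=h$, and $\bU-\lambda\be\in W^{1,2}(\Pi)$.

By (\ref{gam}), $\Phi_k(\Lambda z)$ converges weakly to $\varpi\Psi$, and this limit is nonpositive. The first identity in (\ref{id}) then gives (\ref{PB}). In particular, $\varpi$ is locally constant on $\{\Psi\ne0\}$. By (\ref{sign}), $F\varpi\ge0$ in $\Pi$.

The choice $\Lambda=L$ is allowed by (\ref{neck}). For this choice $\varpi$ is bounded, so $\bU$ is continuous at the origin. By (\ref{drift}), $\bU(0)=\be$.

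\emph{It suffices to prove that $\varpi\equiv0$ for $\Lambda=L$.} Indeed, $\Psi$ is then harmonic with bounded gradient, so $\bU\equiv\be$. By (\ref{stop}) this forces $L=H_k$ for large $k$. Then $h=1$, and hence $\lambda=1$.

\step4 \emph{The case $F<0$.}
Here $\lambda\ge0$ by assumption. Take $\Lambda=L$. The function $\Psi$ is superharmonic in $\Pi$. We show that $\Psi\ge0$.

Suppose first that $H_k$ is tempered along a subsequence. In $\Omega_k^+\setminus B_{\sqrt L}$ we have $\Delta\psi_k\le\bo$. Also $\psi_k\ge0$ on the boundary of this set and at infinity. So $\psi_k\ge-\bo H_k^2$, and $\Psi\ge0$.

Otherwise $h=\infty$, and $H_k$ eventually exceeds every power of $L$. By (\ref{mean}), $\overline U_1(r)$ decreases to a limit $c$. Suppose that $c<0$. By (\ref{mean}) and (\ref{sign}), there is a fixed $K$ such that $\bar u_{k1}(r)\le c/2$ for all tempered $r\ge KL$.

Since $D(\Omega_k)\le C$, one of boundedly many annuli $\{L^{200^i}<|z|<L^{200^{i+1}}\}$, $i\ge1$, has Dirichlet integral as small as we please. By Lemma~\ref{basic}, Lemma~\ref{gap} applies inside it. This gives $M_k(t)\ge cF/2-o(1)>0$ for some $t$. But $M_k(t)\le\lambda F_k\le0$ by (\ref{en}), a contradiction.

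So $c\ge0$. As $\nabla\bU\in L^2$, the oscillation of $\bU$ tends to zero along a sequence of expanding circles. On their upper halves $\Psi\ge-o(1)\,y$. The minimum principle gives $\Psi\ge0$.

In both cases $\Psi>0$ in $\Pi$, by the strong minimum principle. Hence $\varpi$ is constant. Since $\varpi\in L^2(\Pi)$, it is zero. This completes the case $F<0$.

In Steps 5--8 we assume that $F>0$. Then $\lambda\ge1$ by (\ref{Minf}).

\step5 \emph{No vorticity arrives from upstream.}
By (\ref{kato}) and (\ref{sign}), $\Phi_k(x,0)\ge-\bo$ for $x\le-2\sqrt L$.

Let $[X_1,X_2]\times[0,Y]$ be a rectangle in $\{x\le-2\sqrt L\}$ with tempered sides, on which $u_{k1}\ge c>0$. Put $I(x)=\int_0^Y\omega_k\,dy$. By (\ref{id}) and (\ref{sign}),
\[
\bo\ge\Phi_k(x,Y)-\Phi_k(x,0)=\int_0^Yu_{k1}\omega_k\,dy-I'\ge cI-I'-\bo.
\]
So $I(x)\le\bo+e^{-c(X_2-x)}|I(X_2)|$. Using (\ref{sign}) and local estimates, we obtain
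\begin{equation}\label{clean}
|\omega_k|\le\bo\qquad\text{in }[X_1+1,X_2-\sqrt L\,]\times[0,Y-1].
\end{equation}
If $Y=H_k$, this holds up to the wall.

Call a dyadic radius $r\in[32\sqrt L,H_k/32]$ \emph{regular} if
\[
|\bu_k-\bar\bu_k(r)|\le2\delta\qquad\text{for }r/16\le|z|\le16r.
\]
Those with $r\le L/32$ are regular. By Lemma~\ref{basic}(a), only boundedly many are not. By (\ref{mean}), (\ref{drift}) and (\ref{sign}), $\bar u_{k1}(r)\ge1-o(1)$ for all tempered $r\ge\sqrt L$.

Let $r$ be regular and tempered. We claim that
\begin{equation}\label{sector}
|\omega_k|\le\bo\qquad\text{in }\{r/2\le|z|\le4r\}\setminus\Sigma.
\end{equation}
Rescale so that $\bar u_{k1}(r)=1$, and take $y\ge0$. Points with $x\le-r/4$ are covered by (\ref{clean}) for the rectangle $[-9r,-r/8]\times[0,9r]$. The remaining points have $y\ge r/3$. For them we use the box $\{|x|\le8r,\ r/8\le\psi_k\le8r\}$, on whose left side $\omega_k$ is negligible. With $\kappa=1/200$, the function
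\[
e^{2\kappa^2(x+8r)}\bigl(e^{-\kappa(\psi_k-r/8)}+e^{\kappa(\psi_k-8r)}\bigr)+e^{(x-8r)/2}
\]
is a supersolution in the box. It is at least $1$ on the other three sides, and it is $O(e^{-cr})$ at the points in question. This proves (\ref{sector}).

Now (\ref{avg}), (\ref{en}), (\ref{sign}) and (\ref{sector}) give
\begin{equation}\label{mom}
\int_{A_r}|y\,\omega_k|\le Cr
\end{equation}
for regular tempered $r$. By (\ref{neck}), the same bound holds for $\rho\le r\le64\sqrt L$.

So (\ref{iter}) holds for $v=|\omega_k|$ at all but boundedly many tempered dyadic radii. At the others we use the trivial bound $\alpha(4r)\le4\alpha(r)$. Consequently,
\begin{equation}\label{sup}
|\omega_k|\le C/|z|\qquad\text{for tempered }|z|\in[\rho,H_k].
\end{equation}
Wherever (\ref{mom}) holds, (\ref{sup}) and (\ref{mean}) give
\begin{equation}\label{mom2}
\int_{A_r}|\omega_k|\le C\sqrt r,\qquad\operatorname*{osc}_{[r,2r]}\bar u_{k1}\le C/r.
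\end{equation}

\step6 \emph{The eddies.}
Along a subsequence we can group the irregular radii into finitely many scales
\[
L=\Lambda_1\ll\Lambda_2\ll\dots\ll\Lambda_n\le H_k,
\]
with $H_k/\Lambda_n$ bounded. For a fixed $K$, all dyadic radii in $[K\Lambda_j,\Lambda_{j+1}/K]$ are then regular. Let $l$ be the first index such that $l=n$ or $\log\Lambda_{l+1}/\log\Lambda_l\to\infty$. The scales $\Lambda_1,\dots,\Lambda_l$ are tempered. By (\ref{sup}), Step~3 applies to each of them and gives limits $\Psi^j$, $\bU^j$, $\varpi^j\ge0$.

By (\ref{mom}), $\varpi^j$ vanishes near the origin, and also near infinity if $j<n$. If $j=n$, then $\bU^j\to\lambda\be$ uniformly as $|x|\to\infty$. So $\Psi^j>0$ for large $|x|$, and $\varpi^j=0$ there by (\ref{PB}). Hence, using (\ref{mom2}),
\[
\Psi^j=\mu_{j+1}y-G\varpi^j,\qquad\bU^j(0)=\mu_j\be,\qquad\mu_1=1,\quad\mu_j\ge1.
\]
If $l=n$, then $\mu_{l+1}=\lambda$.

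If $\varpi^j\equiv0$, then $\mu_{j+1}=\mu_j$, and we put $\mathcal R_j=0$.

Otherwise Lemma~\ref{euler} applies. Since $U_1^j(0)>0$, the origin does not belong to the base of the eddy $E$. The eddy cannot lie to the left of the origin. If it did, we would have $U_1^j>0$ along a vertical line $x=X<0$ to the right of $E$. By (\ref{clean}), $\varpi_k$ would be negligible on bounded parts of this line. By (\ref{sup}) and the maximum principle, $\varpi^j$ would then vanish for $x<X$, which is false.

So the origin lies upstream of $E$. Define $t_0,T,\beta$ as in Lemma~\ref{euler}, with the origin as the point $(x_0,0)$, and put $\mathcal R_j=(\tan\beta-\beta)/\pi$. Let
\[
Q_1=F,\qquad Q_{j+1}=(1+\mathcal R_j)\,Q_j.
\]
By (\ref{demand}),
\begin{equation}\label{prod}
Q_{l+1}\ge\mu_{l+1}F,\quad\text{with equality only if }\varpi^1=\dots=\varpi^l=0.
\end{equation}
It remains to prove that $Q_{l+1}\le\mu_{l+1}F$.

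\step7 \emph{The boundary layer at one scale.}
Fix $j\le l$, drop this index from the limits, and put $\e=\Lambda_j^{-1/2}$. Then $\e^2\Delta\varpi_k=\bU_k\cdot\nabla\varpi_k$.

Consider the streamline of $\bU$ that issues from the origin. It consists of three open arcs: a segment of the axis, the arc $\Gamma$, and a half-line of the axis. If $\varpi\equiv0$, there is only one arc. We parametrize the streamline by $t=\int|\bU|\,ds$.

On each arc $U_1>0$. So near a compact subarc we may use the coordinates $x$ and $\xi=\Psi_k/\e$. In these coordinates $\varpi_k$ converges weakly-$*$ to a function $w(t,\xi)$, $\xi\in\R$. It is bounded for $t$ away from $0$. Testing the equation with $f(x,\xi)$ gives
\[
\iint\varpi_k\Bigl(f_x+\frac{|\bU_k|^2}{U_{k1}}f_{\xi\xi}+O(\e)\Bigr)dx\,d\xi=0.
\]
Hence $w_t=w_{\xi\xi}$. On $\Gamma$ we have $w\ge0$. On the axis, $w$ is odd in $\xi$ and nonnegative for $\xi>0$.

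We claim that \emph{for $\xi>0$ the two one-sided traces of $w$ agree at each endpoint $z_*$ of $\Gamma$.} Let $g\in C_0^\infty(0,\infty)$ and $\chi=\eta_\tau(z-z_*)$. Test the equation in the upper half-plane with $\e^{-1}g(\xi)\chi$. Using that $\varpi_k$ is bounded, we get
\[
\Bigl|\frac1\e\int\varpi_k\,g\,\bU_k\cdot\nabla\chi\Bigr|\le\frac C\e\int\chi\,|g''(\xi)|\,|\nabla\Psi_k|^2+C\tau^2+o(1).
\]
Put $g_1(\xi)=\int_0^\xi|g''|$. The integral term on the right is a constant times
\[
\int\chi\,\nabla g_1(\xi)\cdot\nabla\Psi_k=-\int g_1(\xi)\,(\chi\varpi_k+\nabla\chi\cdot\nabla\Psi_k)=O(\tau).
\]
The base of $E$ does not contribute to the left-hand side, since $\xi\le0$ just above it. So the left-hand side converges to $|\iint wg\,d\xi\,d\chi|$, taken along the two arcs that meet at $z_*$. Letting $\tau\to0$ proves the claim.

Let $\mathcal G=(4\pi t)^{-1/2}e^{-\xi^2/4t}$, and note that $2\int_0^\infty\xi\,(-\mathcal G_\xi)\,d\xi=1$. Consider the statement
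\begin{equation}\label{Pj}
w\ge-Q_j\,\mathcal G_\xi\qquad\text{on the first arc, for }\xi>0.
\end{equation}
We show that it implies
\begin{gather}
2\int_0^\infty\xi w\,d\xi\ge Q_{j+1}\qquad\text{on the last arc},\label{out}\\
\liminf_{k\to\infty}\int_{\mathcal N}\varpi_k^2\ge Q_{j+1}-Q_j.\label{diss}
\end{gather}
Here $\mathcal N$ is a rectangle that contains $\overline E$ and its mirror image in its interior, and whose closure avoids the origin. If $\varpi\equiv0$, we take $\mathcal N=\emptyset$ and there is nothing to prove.

By the claim, on $\Gamma$ we have $w(t_0+t,\xi)\ge\underline w(t,\xi)$. Here $\underline w$ solves the heat equation on $\R$ with initial value $-Q_j\mathcal G_\xi(t_0,\xi)\mathbf1_{\{\xi>0\}}$. A Gaussian integral gives
\[
\underline w(t,0)=\frac{Q_j}{4\pi}\,\frac{\sqrt{t/t_0}}{t+t_0},\qquad
2\int_0^T\underline w(t,0)\,dt=Q_j\,\frac{\tan\beta-\beta}\pi=Q_{j+1}-Q_j.
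\]
Since $\frac d{dt}\int_0^\infty\xi\underline w\,d\xi=\underline w(t,0)$, we get $2\int_0^\infty\xi\underline w(T,\xi)\,d\xi=Q_{j+1}$. Now (\ref{out}) follows from the claim, because the heat flow of odd functions preserves the first moment.

For (\ref{diss}), take a smooth convex $g$ with $g=0$ on $[0,\infty)$ and $g'=-1$ on $(-\infty,-\theta]$. For large $k$ we have $\Psi_k\ge0$ near $\partial\mathcal N$ in the upper half-plane. So we may test with $g(\xi)$ in $\mathcal N^+$, which gives
\[
\frac1\e\int_{\mathcal N^+}\varpi_k\,g''(\xi)\,|\bU_k|^2=-\int_{\mathcal N^+}g'(\xi)\,\varpi_k^2\le\int_{\mathcal N^+}\varpi_k^2.
\]
By (\ref{sign}), the lower limit of the left-hand side is at least $\int_{t_0}^{t_0+T}\!\int wg''\,d\xi\,dt$. Let $\theta\to0$ and add the contribution of the mirror image. This proves (\ref{diss}).

\step8 \emph{Passing from one scale to the next.}
We prove (\ref{Pj}) by induction on $j\le l$. Put $r_1=L^{1/3}$ if $j=1$. If $j>1$, put $r_1=K'\Lambda_{j-1}$ with $K'$ large and fixed. For small $\tau$ and large $A$, put
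\[
r_2=\tau\Lambda_j,\qquad Y=A\sqrt{r_2},\qquad g(\psi)=\psi\,\eta(|\psi|/Y).
\]
Then
\begin{equation}\label{start}
\liminf_{k\to\infty}J_k(r_1,g)\ge Q_j.
\end{equation}
For $j=1$ we have $g(\psi_k)=\psi_k$ on $A_{r_1}$. So (\ref{start}) follows from (\ref{avg}), (\ref{mom2}), the monotonicity of $M_k$, and (\ref{Minf}). For $j>1$ the integrand of $J_k$ is at least $-\bo$, by (\ref{sign}) and (\ref{sector}). Since $Y\gg\sqrt{r_1}$, (\ref{start}) then follows from (\ref{out}) at the scale $\Lambda_{j-1}$.

Test $\cL\omega_k=0$ with $g(\psi_k)(\eta_{r_2}-\eta_{r_1})$. By (\ref{mom2}),
\[
J_k(r_2,g)-J_k(r_1,g)=\int\omega_k\bigl(g''|\bu_k|^2+g'\omega_k\bigr)(\eta_{r_2}-\eta_{r_1})+o(1).
\]
We have $|g''|\le C|y|/Y^2$ and $g'\ge-C|y|/Y$. By (\ref{mom}) and (\ref{sup}), the right-hand side is at least
\[
-Cr_2/Y^2-C(\log r_2)/Y-o(1)=-C/A^2-o(1).
\]

Let $k\to\infty$ in $J_k(r_2,g)$. By (\ref{sector}), only the positive axis contributes. We find a time $t'\le C\tau$ such that, at the scale $\Lambda_j$,
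\[
2\int_0^{2A\sqrt\tau}\xi'\,w(t',\xi')\,d\xi'\ge Q_j-C/A^2.
\]
For $t>t'$ on the first arc and $\xi>0$,
\[
w(t,\xi)\ge\int_0^{2A\sqrt\tau}\bigl[\mathcal G(t-t',\xi-\xi')-\mathcal G(t-t',\xi+\xi')\bigr]\,w(t',\xi')\,d\xi'.
\]
As $\tau\to0$, the bracket equals $-2\xi'\mathcal G_\xi(t,\xi)(1+o(1))$. Letting $\tau\to0$ and then $A\to\infty$, we obtain (\ref{Pj}).

Now add the inequalities (\ref{diss}) for $j\le l$ to the initial flux $M(\infty)=Q_1$. If $l=n$, then (\ref{en}) gives $Q_{l+1}\le\lambda F=\mu_{l+1}F$.

If $l<n$, put $R=\Lambda_l^2$. Then $\liminf_kM_k(t)\ge Q_{l+1}$ for $t\ge R$. By regularity and (\ref{mom2}), Lemma~\ref{gap} applies with $c=\mu_{l+1}$, and $\bar u_{k1}(t)\to\mu_{l+1}$ for the radius $t$ that it provides. Again $Q_{l+1}\le\mu_{l+1}F$.

By (\ref{prod}), $\varpi^1\equiv0$. By Step~3, $\lambda=1$. Theorem~\ref{T3} is proved. \qed

\begin{proof}[Proof of Theorem~\ref{T2}]
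If $\mu\ne0$, then $\mu\lambda=0$, and Theorem~\ref{T3} gives $\mu=\lambda=0$. This contradiction shows that $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $\ba=\mathbf0$, we have $M(r)=\int_{\Omega\cap B_r}\omega^2$. If $\mu\ne0$, then (\ref{Minf}) in the original variables reads $\mu F=M(\infty)\ge0$. Theorem~\ref{T3} then gives (i).

Let $\mu=0$. By (\ref{en}), $D(\Omega_k)=\int_{\Omega_k}\omega_k^2=\lambda F_k$. Fix $r\ge4/\lambda$ with $|\bar\bu(r)|<\lambda/4$. By (\ref{poin}) and Lemma~\ref{basic}(b) on $[r,H_k]$, we get $D(\Omega_k)\ge c\lambda^2$ with an absolute $c>0$. Hence $F\ge c\lambda$. In particular, $\bu\not\equiv\mathbf0$.

Suppose that $\omega$ has one sign on $S_\rho^+$ for some $\rho\ge R_0$. After the reflection $x\mapsto-x$ if necessary, this sign is nonnegative. By the maximum principle, $\omega\ge0$ in the upper half-plane outside $B_\rho$. There $\psi$ is subharmonic and $|\psi|\le o(1)\,y$ at infinity. So $\psi\le Cy/|z|^2$.

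For $\tau>0$, the function $v=(\omega-\tau)_+$ on this set has bounded support and vanishes near the axis. The measure $\sigma=\cL v$ is nonnegative. Therefore, for $r>\rho$,
\[
\int v\,\cL^*\bigl(\psi(1-\eta_r)\bigr)=\int\psi(1-\eta_r)\,d\sigma
\le\frac Cr\int(1-\eta_r)\,d\sigma\le\frac C{r^2}\int_{A_r}|\omega|\le\frac Cr.
\]
By (\ref{avg}), the lower limit of the left-hand side as $\tau\to0$ is at least $M(r)/2$. Letting $r\to\infty$, we get $\omega\equiv0$. Then $u_1-iu_2$ is holomorphic and vanishes on $\partial\Omega$, so $\bu\equiv\mathbf0$. This contradiction proves (ii).
\end{proof}

Corollary~\ref{C1} follows from Lemma~\ref{chan} and Theorem~\ref{T1}.

\end{document}
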